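\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\mm}[1]{\langle #1\rangle}
\newcommand{\Cy}{\mathcal{C}}
\begin{document}
\title{A Subquadratic-Time Quantum Algorithm for\\ Boolean Matrix Products with $n^{3/2}$ Non-zero Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a quantum algorithm that multiplies two $n\times n$ Boolean matrices in time $\tilde O(n^{2-\varepsilon}+\ell n^{1/2-2\varepsilon})$, where $\ell$ is the number of ones in the product and $\varepsilon>0$ is a very small absolute constant. At $\ell=n^{3/2}$, both Le Gall's quantum bound $\tilde O(n\sqrt\ell+\ell\sqrt n)$ and the best classical bound are quadratic. Our bound is polynomially smaller than both for all $\ell$ in a range around this value. The main ingredient is a classical data structure: for every $\kappa>0$, after truly subquadratic preprocessing, it returns any entry of an $n\times\sqrt n$ by $\sqrt n\times n$ matrix product in time $O(n^\kappa)$.
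\end{abstract}

\section{Introduction}
\subsection{Background}
The Boolean product of two $n\times n$ matrices $A$ and $B$ has a one in position $(i,j)$ when $A[i,k]=B[k,j]=1$ for some $k$. It is the basic step in computing transitive closures and join-project queries. In these applications the product is often sparse, so one looks for \emph{output-sensitive} algorithms, whose cost depends on the number $\ell=n^\delta$ of ones in $AB$.

The fastest classical algorithms use algebraic matrix multiplication. Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix in characteristic zero. It is symmetric in its arguments. OpenAI~\cite{OAI} proved $\omega(1,1,1)\le 9/4$. Uzna\'nski~\cite{Uzn}, and Amanov, van den Berg and Zuiddam~\cite{ABZ}, extended this to
\begin{equation}\label{eq:rect}
\omega(1,t,1)\le 1+t+\frac1{4t}=2+\frac{(t-1/2)^2}{t}\qquad(t\ge 1/2).
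\end{equation}
For $\delta\ge1$, an output-sparse product can be computed in time $n^{\omega(\delta-1,1,1)+o(1)}$ \cite{ABFK,BGGW}, which is $n^{2+o(1)}$ when $\delta\le 3/2$. A classical algorithm needs $\Omega(n^2)$ time even to decide whether $AB=0$.

Quantum algorithms need not read the whole input. Buhrman and \v{S}palek~\cite{BS} obtained time\footnote{The notation $\tilde O$ hides factors polylogarithmic in $n$.} $\tilde O(n^{3/2}\sqrt\ell)$. Jeffery, Kothari and Magniez~\cite{JKM} showed that the query complexity is $\tilde\Theta(n\sqrt\ell)$. Le Gall~\cite{LG} then obtained time $\tilde O(n\sqrt\ell+\ell\sqrt n)$. To our knowledge this is still the best quantum bound for $\delta\le3/2$, and the classical bound is the best one for $\delta\ge 3/2$.

The two approaches meet at $\delta=3/2$. The product of a $\sqrt n\times n$ matrix by an $n\times n$ matrix shows why. Quantum search spends $\sqrt n$ steps on each of the $n^{3/2}$ outputs, and an algebraic algorithm reads all $n^2$ entries of the second matrix. Yet $\tilde O(n^{7/4})$ quantum queries suffice. Can the time also be made subquadratic?

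A related classical barrier was broken recently. Alman and Vassilevska Williams~\cite{AV} preprocess an $n\times D$ and a $D\times n$ matrix in truly subquadratic time and then return any entry of the product quickly. They allow an arbitrarily small polynomial query time when $D\le n^{0.12}$. Majdoddin~\cite{Maj} extended their construction to $D\le n^{0.172}$. Alman, Nogler and Vassilevska Williams~\cite{ANV} reached $D=\sqrt n$, with preprocessing time $O(n^{1.9997334})$ and query time $O(n^{0.4997334})$. They deduced faster algorithms for products whose inputs are sparse as well. Here the inputs are arbitrary.

\subsection{Statement of our results}
Our main result answers the question above.

\begin{theorem}\label{thm:main}
There are a constant $\varepsilon>0$ and a quantum algorithm that multiplies two $n\times n$ Boolean matrices whose product has $\ell$ ones in time
\[
\tilde O\bigl(n^{2-\varepsilon}+\ell\, n^{1/2-2\varepsilon}\bigr).
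\]
In particular, the time is $\tilde O(n^{2-\varepsilon})$ whenever $\ell\le n^{3/2+\varepsilon}$.
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{lll}
\hline
 & Time & At $\ell=n^{3/2}$\\ \hline
Classical \cite{ABFK,BGGW} & $n^{\omega(\delta-1,1,1)+o(1)}$ & $n^{2+o(1)}$\\
Quantum \cite{LG} & $\tilde O(n\sqrt\ell+\ell\sqrt n)$ & $\tilde O(n^2)$\\
Theorem~\ref{thm:main} & $\tilde O(n^{2-\varepsilon}+\ell n^{1/2-2\varepsilon})$ & $\tilde O(n^{2-\varepsilon})$\\
Quantum lower bound \cite{JKM} & $\Omega(n\sqrt\ell)$ & $\Omega(n^{7/4})$\\ \hline
\end{tabular}
\caption{Bounds for output-sensitive Boolean matrix multiplication.}
\end{table}

The new bound is polynomially below Le Gall's for every $\delta>3/2-\varepsilon$. For $3/2-\varepsilon<\delta<3/2+2\varepsilon$ it is polynomially below all earlier bounds, and below the cost of every classical algorithm. The constant $\varepsilon$ given by our proof is extremely small, and we do not compute it. Away from $\delta=3/2$, one of the earlier algorithms remains faster.

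Le Gall~\cite[Theorem 2]{LG} showed that beating $\ell\sqrt n$ polynomially by quantum search alone would give a search-based algorithm with exponent below $5/2$ for dense products. Our algorithm also uses algebraic identities, so it leaves that problem open.

The algorithm makes about $n^{7/4}$ calls to a data structure with $D=\sqrt n$. It therefore needs query time below $n^{1/4}$, which the bound of~\cite{ANV} does not provide. Our second result supplies it.

\begin{theorem}\label{thm:ds}
For every $\kappa>0$ there is $\gamma>0$ with the following property. Let $U$ and $V$ be $n\times D$ and $D\times n$ matrices of $O(\log n)$-bit integers, with $D\le\sqrt n$. A classical randomized algorithm preprocesses them in time $\tilde O(n^{2-\gamma})$ so that, with high probability, every entry of $UV$ can then be computed in time $O(n^\kappa)$. The query procedure is deterministic, does not modify the stored data, and uses polylogarithmic workspace.
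\end{theorem}

\subsection{Overview of our techniques}
We first treat products in which $A$ has $\sqrt n$ rows (Section~\ref{sec:thin}). As in \cite{JKM,LG}, we record the ones found so far and search for new ones. We search over the entries $(k,j)$ of $B$. Whether such an entry yields a new one is determined by one entry of an $n\times\sqrt n\times n$ product of two \emph{known} matrices, so Theorem~\ref{thm:ds} applies. Random sampling ensures that the data structure is rebuilt only $O(\log n)$ times. Hashing reduces a general product to such products, together with products that (\ref{eq:rect}) already handles in subquadratic time (Section~\ref{sec:red}).

The data structure (Section~\ref{sec:ds}) follows the plan of~\cite{AV}. In a recursive bilinear algorithm, intermediate results used by many outputs are precomputed, and the others are computed on demand. This works if most multiplications of the algorithm are used by few outputs.

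The main work is to show that such algorithms exist for inner dimension $\sqrt n$ (Section~\ref{sec:fan}). We charge $d^s$ for a multiplication used by $d$ outputs, where $s$ is small. The trivial bound on the resulting exponent is $2+2s$, and we need $2+o(s)$. We rework the spectral proof of $\omega(1,1/2,1)=2$ from \cite{OAI,Uzn} with these charges. The separation and splitting constructions that we use come from those papers. The new difficulty is that changes of basis on the outputs are no longer free. We write them as short sequences of elementary steps and show that each step costs only about $s^{3/2}$. This uses the fact that (\ref{eq:rect}) has slope zero at $t=1/2$, which is also exploited, in a different way, in~\cite{ANV}.

\section{Preliminaries}\label{sec:prelim}
We use the model of~\cite{LG}. The entries of $A$ and $B$, and classical data written by the algorithm, can be read in superposition at polylogarithmic cost. All computational steps are counted. ``With high probability'' means with probability $1-n^{-c}$ for an arbitrarily large constant $c$.

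We need two standard forms of quantum search \cite{Gro,BBHT}. Suppose that a set of size $X$ contains an unknown number $t$ of solutions, and that testing one element takes time $q$. With high probability:
\begin{itemize}
\item $\min(m,t)$ distinct solutions can be listed in time $\tilde O(q\sqrt{X(1+\min(m,t))})$;
\item if $t\ge m$, a uniformly random solution can be drawn in time $\tilde O(q\sqrt{X/m})$.
\end{itemize}

The algorithm of \cite{LG} also outputs a witness $k$ for each one in $AB$. Witnesses can be added by a standard method~\cite{Sei}. For each $i\le\lceil\log_2 n\rceil$, repeat $O(\log n)$ times: keep each inner index with probability $2^{-i}$, and for each bit position compute the product restricted to the kept indices having that bit set. With high probability, each one in $AB$ has exactly one kept witness in some trial. Its bits can then be read off and checked. This takes $\tilde O(1)$ products, each with at most $\ell$ ones, so we ignore witnesses from now on.

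A \emph{system} $T$ is a finite family $(T_m)$ of complex bilinear forms in variables $x$ and $y$. The forms are its \emph{outputs}, and $|T|$ is their number. We write $S\oplus T$ for the direct sum, $S\otimes T$ for the tensor product, and $mT$ for the direct sum of $m$ copies of $T$. The system $1$ has the single output $xy$. The outputs of $\mm{a,b,c}$ are the entries of the product of an $a\times b$ and a $b\times c$ matrix.

\begin{definition}
A bilinear algorithm for $T$ is a family of identities $T_m=\sum_{r=1}^R c_{m,r}\,\alpha_r(x)\beta_r(y)$, where $\alpha_r,\beta_r$ are linear forms. The fan-out $d_r$ of multiplication $r$ is the number of $m$ with $c_{m,r}\ne0$. Multiplications of fan-out zero are omitted. For $0<s<1$, let $R_s(T)$ be the minimum of $\sum_r d_r^{\,s}$ over all bilinear algorithms for $T$.
\end{definition}

\section{Computing a Product with $\sqrt n$ Rows}\label{sec:thin}
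In this section we combine the data structure with quantum search.

\begin{proposition}\label{prop:thin}
Suppose that Theorem~\ref{thm:ds} holds for $\kappa=1/8$ with some $\gamma\le1/8$. Then, for $D\le \sqrt n$, a quantum algorithm multiplies a $D\times n$ Boolean matrix $A$ by an $n\times n$ Boolean matrix $B$, with high probability, in time $\tilde O(n^{2-\gamma})$.
\end{proposition}

\begin{proof}
We read $A$ and maintain a $D\times n$ matrix $C\le AB$, initially zero. Call a pair $(k,j)$ \emph{live} if $B[k,j]=1$ and
\begin{equation}\label{eq:live}
\sum_{i}A[i,k]\,(1-C[i,j])>0 .
\end{equation}
Then $C=AB$ exactly when no pair is live. To \emph{process} a pair with $B[k,j]=1$, we list by quantum search all $i$ with $A[i,k]=1$ and $C[i,j]=0$, and set these entries of $C$ to one. This costs $\tilde O(\sqrt D)$, plus $\tilde O(\sqrt D)$ per new one. A processed pair is not live, and a pair that is not live never becomes live.

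Let $m=8Dn$. The algorithm repeats the following round.
\begin{enumerate}
\item Build the data structure for $U=A^{\mathsf T}$ and $V[i,j]=1-C[i,j]$. Let $S$ be the set of pairs that are live at this moment. The sum in (\ref{eq:live}) is $(UV)[k,j]$, so membership in $S$ can be tested in superposition in time $\tilde O(n^{1/8})$.
\item List $\min(m,|S|)$ elements of $S$. If there are fewer than $m$, process them all and stop.
\item Otherwise draw $m$ independent uniform elements of $S$ and process them in turn.
\end{enumerate}
Since $m=O(n^{3/2})$, a round takes time
\[
\tilde O\bigl(n^{2-\gamma}+n^{1/8}\sqrt{n^2m}+m\sqrt D\bigr)=\tilde O(n^{2-\gamma}+n^{15/8})=\tilde O(n^{2-\gamma}).
\]

It remains to bound the number of rounds. Call a sample in Step 3 \emph{good} if, when its turn comes, either it is live or fewer than half of the pairs of $S$ are live. Conditioned on the past, each sample is good with probability at least $1/2$. Hence, with probability $1-e^{-\Omega(n)}$, more than $Dn$ samples are good. At most $Dn$ samples are live at their turn, since each of these adds a one to $C$. So the round at least halves the number of live pairs, and there are $O(\log n)$ rounds.
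\end{proof}

\section{Reduction to Products with $\sqrt n$ Rows}\label{sec:red}
We now turn to square matrices. Compressing a sparse product by hashing is a known technique (see \cite{Pagh,ABFK}). Here it must be done without reading the inputs in full.

\begin{proposition}\label{prop:red}
Suppose that the conclusion of Proposition~\ref{prop:thin} holds, and let $\varepsilon=\gamma/20$ and $\Lambda=n^{3/2+\varepsilon}$. Then a quantum algorithm multiplies two $n\times n$ Boolean matrices whose product has at most $\Lambda$ ones, with high probability, in time $O(n^{2-\varepsilon})$.
\end{proposition}

\begin{proof}
Let $\tau=\gamma/2=10\varepsilon$.

\emph{Reading one factor.} For each $k$, the number of ones in column $k$ of $A$ times the number in row $k$ of $B$ is at most $\Lambda$. We list up to $\lfloor\sqrt\Lambda\rfloor+1$ ones in each of the two. At least one list is shorter than this, and is therefore complete. The total time is $\tilde O(n^{3/2}\Lambda^{1/4})=\tilde O(n^{15/8+\varepsilon/4})$. Let $A_1$ keep the columns of $A$ known to be completely listed, and let $B_2$ keep the rows of $B$ with the other indices. Then $AB=A_1B\vee AB_2$. The two terms are symmetric under transposition. We may thus assume that $A$ is given as a list of at most $n\sqrt\Lambda$ ones.

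\emph{Hashing.} Initially all columns of $B$ are \emph{active}. We run one stage for each value $d=2^e\lceil\sqrt n\rceil\le n^{1-\tau}$, with $e=0,1,\dots$. A stage consists of $O(\log n)$ independent trials.

In a trial, put the row indices at random into $4d$ buckets. Form a matrix $A'$ with one row for each bucket, bit position and bit value. This row is the OR of the rows of $A$ whose index lies in that bucket and has that value at that position. The matrix $A'$ has $\tilde O(d)$ rows, and a search tree containing its ones is built in time $\tilde O(n\sqrt\Lambda)$. Multiply $A'$ by the active columns of $B$. For an active column $j$, the result shows whether each bucket contains none, one or several of the indices $i$ with $(AB)[i,j]=1$. Indeed, there are several exactly when both values occur at some bit position. When there is exactly one, we read off $i$ and output $(i,j)$.

A column stays active after the stage if at least $d/2$ of its buckets were non-empty in some trial. Suppose that a column of $AB$ has at most $d$ ones. Each is alone in its bucket with probability at least $3/4$, so all are found with high probability. Suppose instead that it has more than $d$ ones, and fix $d$ of them. By Markov's inequality, with probability at least $1/2$ at most half of these collide with one another. The column therefore stays active with high probability. Finally, a column that stays active has at least $d/2$ ones, so at most $2\Lambda/d$ columns do.

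\emph{Cost of a stage.} Write $d=n^{1/2+t}$. If $t\le\tau$, we cut $A'$ into $\tilde O(n^\tau)$ groups of at most $\sqrt n$ rows and use Proposition~\ref{prop:thin}. This takes time $\tilde O(n^{2-\tau})$.

If $t>\tau$, there are $O(\Lambda/d)=O(n^{1-t+\varepsilon})$ active columns. Put $u=\min(t,1/2-t)\in[\tau,1/4]$. Up to transposition, we need $\tilde O(n^\varepsilon)$ products of the shape
\[
\mm{n^{1/2+u},n,n^{1-u}}=\mm{\sqrt m,m,m}\otimes\mm{n^{3u},n^{3u},n^{3u}}\otimes\mm{1,n^u,1},\qquad m=n^{1-4u}.
\]
We compute them classically over the integers. By (\ref{eq:rect}) at $1/2$ and at $1$, each has exponent at most $2(1-4u)+\frac{27}4u+u=2-u/4$. The stage takes time at most $n^{2-\tau/4+\varepsilon+o(1)}=n^{2-3\varepsilon/2+o(1)}$.

\emph{The remaining columns.} After the last stage, $O(n^{1/2+\tau+\varepsilon})$ columns are active. We split them into groups of at most $\sqrt n$ and apply Proposition~\ref{prop:thin} to the transposed products. This takes time $\tilde O(n^{2-\tau+\varepsilon})$. All the costs above are $O(n^{2-\varepsilon})$, even after multiplication by polylogarithmic factors.
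\end{proof}

\section{Reading One Entry of a Product}\label{sec:ds}
This section turns a bilinear algorithm with small fan-outs into a data structure. Pruning the recursion, and sharing the encodings between blocks, are ideas of~\cite{AV}.

\begin{proposition}\label{prop:ds}
Let $0<\kappa<1$. Suppose that $R_s(\mm{b^2,b,b^2})\le b^{4+\kappa s/4}$ for some $0<s<1$ and some integer $b\ge2$. Then Theorem~\ref{thm:ds} holds for this $\kappa$ with $\gamma=\kappa s/8$.
\end{proposition}

\begin{proof}
Fix such a bilinear algorithm, with $R$ multiplications, and let $\Sigma=\sum_r d_r^{\,s}$. The outputs are linearly independent, so $b^4\le R\le\Sigma$. The algorithm and its zero coefficients are described by polynomial equations over $\mathbb Q$. By the Nullstellensatz we may take its coefficients in a fixed number field. All numbers below then have $O(\log n)$-bit representations, and exact arithmetic has polylogarithmic cost.

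Put $d^*=n^{\kappa/2}$ and $g=(d^*)^s$. Let $L$ be maximal with $N=b^{2L}\le n/g$. Then
\[
\Sigma^L\le N^2n^{\kappa s/8}.
\]
After padding, cut $U$ into $N\times\sqrt N$ blocks and $V$ into $\sqrt N\times N$ blocks. There are $O(g^{3/2})$ blocks and $O(g^{5/2})$ block products. Each entry of $UV$ is a sum of $O(\sqrt g)$ entries of block products.

Consider the recursive application of the bilinear algorithm to one block product. Its subproblems $U_wV_w$ are indexed by words $w=r_1\cdots r_t$ with $t\le L$, and have shape $\mm{b^2,b,b^2}^{\otimes(L-t)}$. The $m$-th sub-block of $U_wV_w$ equals $\sum_r c_{m,r}U_{wr}V_{wr}$. Let $d_w=d_{r_1}\cdots d_{r_t}$, and call $w$ \emph{heavy} if $d_w>d^*$. Since $\sum_{|w|=t}d_w^{\,s}=\Sigma^t$, at most $\Sigma^t/g$ words of length $t$ are heavy.

\emph{Preprocessing.} List the heavy words once, in time $\tilde O(\Sigma^L)$. The matrices $U_w$ depend only on the block of $U$, and the $V_w$ only on the block of $V$. We store all of them, at cost $\tilde O(\sum_t R^tb^{3(L-t)})=\tilde O(\Sigma^L)$ per block. For each block product and each heavy word $w$ of length $t$, we also compute and store $U_wV_w$, in time $\tilde O(R^{L-t})$. This costs $\tilde O(\Sigma^L/g)$ per block product. The total is
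\[
\tilde O(g^{3/2}\Sigma^L)=\tilde O(n^{2+\kappa s/8}g^{-1/2})=\tilde O(n^{2-\kappa s/8}).
\]

\emph{Queries.} A position in a block product is a sequence $(m_1,\dots,m_L)$ of outputs of $\mm{b^2,b,b^2}$. We evaluate the recursion depth-first, with polylogarithmic workspace. At a heavy word we look up the required entry. At any other word of length $L$ we multiply two stored numbers. At any other word $w$, of length $t$, we visit the words $wr$ with $c_{m_{t+1},r}\ne0$.

For a uniformly random position, a word $w$ of length $t$ is visited with probability at most $d_w/b^{4t}$. The expected number of visited words that are not heavy is thus at most $(L+1)d^*\Sigma^L/N^2$, and each has $O(1)$ children. The expected time for an entry of $UV$ is
\[
\tilde O(\sqrt g\,d^*n^{\kappa s/8})\le\tilde O(n^{7\kappa/8}).
\]

To make the position uniform, apply one random cyclic shift to the rows inside all blocks of $U$ before preprocessing, and an independent shift to the columns inside all blocks of $V$. Any fixed entry is then computed within twice the expected time with probability at least $1/2$. Build $O(\log n)$ independent copies, and let a query try each of them with this time limit. With high probability, all $n^2$ entries are answered by some copy.
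\end{proof}

\section{Bilinear Algorithms with Small Fan-out}\label{sec:fan}
This section proves that the hypothesis of Proposition~\ref{prop:ds} can always be met.

\begin{proposition}\label{prop:fan}
For every $\nu>0$ there are $s\in(0,1)$ and an integer $b\ge2$ such that $R_s(\mm{b^2,b,b^2})\le b^{4+\nu s}$.
\end{proposition}

The proof needs several lemmas. We first pass to a dual problem, then bound the cost of changing the basis of the outputs, and finally adapt the constructions of \cite{OAI,Uzn}.

\subsection{Characters}
Write $S\le_d T$ if, after linear substitutions for $x$ and for $y$ in $T$, each output of $S$ is a linear combination of outputs of $T$, and each output of $T$ is used at most $d$ times. This implies $R_s(S)\le d^sR_s(T)$. The function $R_s$ is subadditive under $\oplus$ and submultiplicative under $\otimes$.

\begin{definition}
An $s$-character is a map $F$ from systems to non-negative reals that is additive under $\oplus$, is multiplicative under $\otimes$, has $F(1)=1$, and satisfies $F(S)\le d^sF(T)$ whenever $S\le_dT$.
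\end{definition}

Note that $F(S)\le\sum_iF(S_i)$ if the $S_i$ together contain all outputs of $S$, or if $S$ is their outputwise sum. In both cases $S\le_1\bigoplus_iS_i$.

We use Strassen's spectral theorem \cite{Str,WZ} in the following form. Let a commutative semiring containing $\mathbb N$ have a preorder $\preceq$ that is compatible with sums and products and agrees with the usual order on $\mathbb N$. Suppose that for all $S$ and $T\ne0$ there is an integer $m$ with $S\preceq mT$. Then, for $T\succeq 1$, the limit of $\min\{m:T^L\preceq m\}^{1/L}$ is the maximum of $F(T)$ over the monotone semiring homomorphisms $F$ to $\mathbb R_{\ge0}$.

\begin{lemma}\label{lem:dual}
Let $T$ be a non-zero system and $\rho\ge|T|$. If $F(T)\le\rho$ for all $s$-characters $F$, then for every $\rho'>\rho$ there is $L\ge1$ with $R_s(T^{\otimes L})\le(\rho')^L$.
\end{lemma}

\begin{proof}
Systems, identified when each is $\le_1$ the other, form a commutative semiring. By Fekete's lemma we can define $r(S)=\lim_m R_s(mS)/m$. This function is subadditive and submultiplicative, with $r(mS)=m\,r(S)$ and $r(1)=1$. Let $\bar r(S)=\lim_L r(S^{\otimes L})^{1/L}$.

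Write products by juxtaposition. Define $S\preceq S'$ to mean that $\bar r(SU\oplus V)\le\bar r(S'U\oplus V)$ for all $U,V$. This preorder is compatible with sums and products. If $S\le_dS'$ and $k\ge d^s$ is an integer, then
\[
r\bigl((SU\oplus V)^L\bigr)\le\sum_{t}\binom Lt k^t\,r\bigl((S'U)^tV^{L-t}\bigr)\le(L+1)\,r\bigl((kS'U\oplus V)^L\bigr),
\]
because each term of the sum is the value of $r$ on a direct summand of the last system. Hence $S\preceq kS'$. In particular, $\le_1$ implies $\preceq$. We also have $\bar r(m)=m$, every system is $\le_1$ some integer, and $1\le_1S$ for $S\ne0$. So the spectral theorem applies.

A monotone homomorphism satisfies $F(S)^L\le\lceil d^{sL}\rceil F(S')^L$ whenever $S\le_dS'$, so it is an $s$-character. Since $T^L\preceq m$ implies $\bar r(T)^L\le m$, we get $\bar r(T)\le\rho$.

Fix $\rho<\rho_1<\rho'$. There are $j$ and $m$ such that $S=T^{\otimes j}$ and $\sigma=\rho_1^j$ satisfy $R_s(mS)\le m\sigma$. Take an optimal algorithm for $S^{\otimes L}$, sort its multiplications by decreasing fan-out, and cut the list into groups of $m$, padding the last group. In $S^{\otimes L}\otimes S$, each group becomes an instance of $mS$. A group with largest fan-out $d$ costs at most $d^sm\sigma$. Except for the first group, $md^s$ is at most the sum of the $d_r^{\,s}$ in the preceding group. Therefore
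\[
R_s(S^{\otimes(L+1)})\le\sigma R_s(S^{\otimes L})+m\sigma|S|^{sL}.
\]
As $|S|^s<\sigma$, this gives $R_s(S^{\otimes L})=O(\sigma^L)$, and the lemma follows for large $L$.
\end{proof}

We also view a system as the trilinear form $\sum_m z_mT_m(x,y)$, with \emph{legs} $x,y,z$. Delete some variables, and give integer weights to the others so that every remaining monomial has non-negative weight. The system $S$ of the monomials of weight zero is a \emph{degeneration} of $T$. We use the same word for a sequence of such steps.

Degeneration does not increase $F$. To see this, multiply each variable of weight $w$ by $t^w$. Then $S^{\otimes L}$ is the constant term of a polynomial in $t$ of degree $O(L)$ whose values at $t\ne0$ are $\le_1T^{\otimes L}$. Interpolation gives $F(S)^L\le O(L)F(T)^L$.

Let $E_x(M)=\mm{1,1,M}$, $E_y(M)=\mm{M,1,1}$ and $E_z(M)=\mm{1,M,1}$. Thus $E_\star(M)$ has one variable on leg $\star$ and pairs the $M$ variables of the other two legs. The function $M\mapsto F(E_\star(M))$ is completely multiplicative, non-decreasing, and between $1$ and $M$. So it equals $M^{p_\star}$ for some $p_\star\in[0,1]$.

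From now on $s$ is sufficiently small, the constants in $O(\cdot)$ are absolute, and
\[
\lambda=\ln(1/s),\qquad \eta=\sqrt s\,\lambda,\qquad \mu=s\lambda\eta=s^{3/2}\lambda^2 .
\]
We will show that every $s$-character $F$ satisfies
\begin{equation}\label{eq:goal}
p_x+p_y+p_z/2\le2+O(s^{7/6}\lambda^3).
\end{equation}
Fix $F$, and assume for the rest of the section that $p_x+p_y+p_z/2\ge2$, since otherwise (\ref{eq:goal}) holds. In an algorithm for $\mm{m,\lceil m^t\rceil,m}$, all fan-outs are at most $m^2$. Hence $p_x+p_y+tp_z\le\omega(1,t,1)+2s$. For $t=1/2+\sqrt s$ the right side is at most $2+4s$, by (\ref{eq:rect}). It follows that $p_z\le4\sqrt s$, and then that $p_x,p_y\ge1-2\sqrt s$. Consequently
\begin{equation}\label{eq:near}
M^{p_z}\le e^{O(\eta)}\quad\text{and}\quad M^{p_x},M^{p_y}\ge e^{-O(\eta)}M\qquad\text{for }1\le M\le s^{-12}.
\end{equation}

\subsection{Changing the basis of the outputs}
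Let $I,J,K$ be intervals of integers with $K\subseteq I+J$. The \emph{window} on $I,J,K$ is the system with outputs $\sum_{i\in I,\,j\in J,\,i+j=m}x_iy_j$ for $m\in K$. A \emph{segment} is a system with outputs $\sum_{i\in I}x_iy'_{m-i}$ for $m$ in an interval $K$, where the $y'_j$ are arbitrary linear forms in $y$. Let $\Cy_k$ be the cyclic convolution of length $k$, and put $f_k=F(\Cy_k)/k$.

The next lemma shows that, at a given scale, the value of a window is nearly proportional to its number of outputs.

\begin{lemma}\label{lem:window}
Let $k\ge1/s$ be an integer.
\begin{enumerate}
\item[(a)] A segment with $|I|\le s^{-10}k$ has value at most $e^{O(\eta)}(|K|+k)f_k$.
\item[(b)] A window with $k/s\le|I|,|J|,|K|\le s^{-10}k$ has value at least $e^{-O(\eta)}|K|f_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k'=\lceil sk\rceil\le2sk$.

(a) Cut $I$ into $M\le s^{-12}$ intervals of length at most $k'$, and $K$ into $M'=\lceil|K|/(k-k')\rceil$ intervals of length at most $k-k'$. The terms belonging to one pair of intervals involve fewer than $k$ consecutive forms $y'_j$. Reducing indices modulo $k$ shows that they form a system $\le_1\Cy_k$. The segment is thus $\le_1M'\,\Cy_k\otimes E_z(M)$, and (\ref{eq:near}) gives the bound.

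(b) Let $S$ be the full product of two polynomials with $k'$ and $k+k'$ coefficients. Cutting $x$ into intervals of length at most $k'$ and extending $y$ periodically gives $\Cy_k\le_1S\otimes E_z(\lceil k/k'\rceil)$. So $F(S)\ge e^{-O(\eta)}kf_k$.

Let $h=k+2k'$, $m_1=\lfloor|I|/h\rfloor$ and $m_2=\lfloor|J|/h\rfloor$. Translate the intervals so that $I$ and $J$ start at $0$. Keep only the variables $x_{uh+i}$ with $u<m_1$ and $0\le i<k'$, and $y_{vh+j}$ with $v<m_2$ and $0\le j<k+k'$. Keep the blocks of outputs $[wh,wh+h)$ that lie in $K$ and have $w\le m_1+m_2-2$. There are at least $|K|/h-5$ such blocks. What remains is $S\otimes W'$, where $W'$ is a window on $[0,m_1)$ and $[0,m_2)$ with one output per block.

In $W'$, delete output $m_2-1$ if it is present. Give weight $0$ to $x_0$ and $y_{m_2-1}$, weight $1$ to the other input variables, and weight $-1$ to all outputs. Each output keeps exactly one monomial, either $x_0y_v$ with $v<m_2-1$ or $x_uy_{m_2-1}$ with $u>0$. So $W'$ degenerates to $E_x(n_1)\oplus E_y(n_2)$ with $n_1+n_2\ge|K|/h-6\ge(1-O(s))|K|/k$. Now apply (\ref{eq:near}).
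\end{proof}

A \emph{shear} splits the outputs of a system into two equal halves $Z_1$ and $Z_2$, matches them one-to-one, and adds to each output of $Z_2$ a multiple, possibly zero, of its partner. A shear and its inverse use each output at most twice. So a shear changes $\ln F$ by at most $s\ln2$.

The key lemma gives a much smaller bound when each half carries about half of the value. Its proof is in the spirit of the non-rigidity of Kronecker powers~\cite{Alm}, and uses a covering of type classes of the kind found in~\cite{Vra}.

\begin{lemma}\label{lem:shear}
Let $T'$ be obtained from $T\neq0$ by a shear, and let $\theta\ge s\lambda$. Suppose that both halves of $T$ have value at most $e^\theta F(T)/2$, and both halves of $T'$ have value at most $e^\theta F(T')/2$. Then $\ln F(T')\le\ln F(T)+5s\lambda\theta$.
\end{lemma}

\begin{proof}
Let $T^{(u)}$ consist of the outputs of $T^{\otimes L}$ with exactly $u$ coordinates in $Z_2$, and put $\delta_u=|u/L-1/2|$. We first show that
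\begin{equation}\label{eq:type}
F(T^{(u)})\le O(L^2)\,F(T)^L\,e^{(2\theta\delta_u-2\delta_u^2)L}.
\end{equation}
By symmetry assume $u\ge L/2$, and let $v=2u-L=2\delta_uL$. For a set $X$ of $v$ coordinates, the outputs whose coordinates in $X$ all lie in $Z_2$ form a system of value at most $F(T)^L(e^\theta/2)^v$. A random $X$ lies inside a given set of $u$ coordinates with probability
\[
\binom{L-v}{u-v}\Big/\binom Lu\ \ge\ \frac{2^{L-v}}{(L+1)\binom Lu},
\]
since $u-v=(L-v)/2$. By a union bound, some $O(L^2)\binom Lu2^{v-L}$ of these systems cover $T^{(u)}$. Together with $\binom Lu2^{-L}\le e^{-2\delta_u^2L}$, this proves (\ref{eq:type}).

The same bound holds for $T'$. Choose $t$ with $F(T'^{(t)})\ge F(T')^L/(L+1)$. For large $L$, the bound forces $\delta_t\le2\theta$.

Expand each output of $T'^{(t)}$ as a combination of outputs of the systems $T^{(u)}$ with $u\le t$. An output of $T^{(u)}$ is used at most $\binom L{t-u}\le(1+s)^Ls^{-(t-u)}$ times, and $t-u\le(2\theta+\delta_u)L$. Hence
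\[
F(T'^{(t)})\le\sum_{u\le t}e^{(s^2+s\lambda(2\theta+\delta_u))L}\,F(T^{(u)}).
\]
When $\delta_u\le2\theta$ we use $F(T^{(u)})\le F(T)^L$. When $\delta_u>2\theta$ we use (\ref{eq:type}) and $2\theta\delta_u-2\delta_u^2\le-s\lambda\delta_u$. Every term is then at most $O(L^2)F(T)^Le^{(s^2+4s\lambda\theta)L}$. Take $L$-th roots, let $L\to\infty$, and use $s^2\le s\lambda\theta$.
\end{proof}

\begin{lemma}\label{lem:seq}
Let $T'$ be obtained from $T$ by $h=O(\lambda)$ shears, and let $k\ge1/s$. Suppose that $F(T)\ge e^{-O(\eta)}|T|f_k$. Suppose also that, before and after each shear, each of its halves can be partitioned into at most $s|T|/k$ segments with $|I|\le s^{-10}k$. Then $\ln F(T')\le\ln F(T)+O(h\mu)$.
\end{lemma}

\begin{proof}
Every intermediate system has value at least $2^{-sh}F(T)\ge e^{-O(\eta)}|T|f_k$. By Lemma~\ref{lem:window}(a), every half has value at most $e^{O(\eta)}(1/2+s)|T|f_k$. So Lemma~\ref{lem:shear} applies to each shear with $\theta=O(\eta)$.
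\end{proof}

Our first application is to the fast Fourier transform.

\begin{lemma}\label{lem:fft}
There is $c_s$, depending only on $s$, such that $F(\Cy_N)\le c_sN^{1+O(\mu)}$ for all powers of two $N$.
\end{lemma}

\begin{proof}
It suffices to show $F(\Cy_{2N})\le2e^{O(\mu)}F(\Cy_N)$ for $N\ge s^{-3}$. Let $G$ and $G'$ be the first and the last $N$ outputs of $\Cy_{2N}$. The system $T=(G+G',\,G-G')$ consists of the products of the two input polynomials modulo $t^N-1$ and modulo $t^N+1$. By Chinese remaindering on the inputs, and rescaling by powers of a primitive $2N$-th root of unity, $F(T)=2F(\Cy_N)$. Two shears take $T$ to $(G+G',\,2G)$ and then to $(G',\,2G)$, which has the value of $\Cy_{2N}$.

Let $k=\lceil s^2N\rceil$. Each half above is a single segment with $|I|=2N$. The full product of two polynomials with $N/2$ coefficients is $\le_1\Cy_N$, so Lemma~\ref{lem:window}(b) gives $F(T)\ge e^{-O(\eta)}|T|f_k$. Lemma~\ref{lem:seq} completes the proof.
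\end{proof}

\subsection{Separating and splitting convolutions}
We say that $T=\sum_hT^h$ is a \emph{sum sharing leg $\star$} if its non-zero blocks $T^h$ use pairwise disjoint variables on each of the other two legs. The following is the separation inequality of~\cite{OAI}, with the weights used in~\cite{Uzn}. Lemma~\ref{lem:fft} pays for the Fourier transform in their proof.

\begin{lemma}\label{lem:sep}
Let $T=\sum_hT^h$ be a sum sharing leg $\star$, and let $q$ be a probability distribution on its blocks, with entropy $H(q)=-\sum_hq_h\ln q_h$. Then
\[
\ln F(T)\ge(p_\star-O(\mu))H(q)+\sum_hq_h\ln F(T^h).
\]
\end{lemma}

\begin{proof}
Number the blocks $1,\dots,M$, and let $N\in[2M,4M)$ be a power of two. After relabelling its outputs, $\Cy_N$ is the sum of all monomials whose three indices add up to $0$ modulo $N$. Each variable of $T\otimes\Cy_N$ carries such an index. Keep only the following variables, where $g,u,v\in\{1,\dots,M\}$:
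\begin{itemize}
\item on the shared leg, those with index $g$, with weight $g^2$;
\item on the second leg, those of block $h$ with index $u$, with weight $2hu-h^2$;
\item on the third leg, those of block $h$ with index $-h-v$, with weight $-2hv$.
\end{itemize}
A remaining monomial has $g+u=h+v$ over the integers, so its weight is $(g-h)^2$. The weight is zero exactly when $g=h$ and $u=v$. The degeneration is therefore $\bigoplus_hT^h\otimes E_\star(M)$, and Lemma~\ref{lem:fft} gives
\[
c_s(4M)^{1+O(\mu)}F(T)\ge M^{p_\star}\sum_hF(T^h).
\]
The system $T^{\otimes L}$ is again a sum sharing leg $\star$, with blocks indexed by words. Keep the words with one fixed vector of letter frequencies, tending to $q$ as $L\to\infty$. There are $e^{(H(q)+o(1))L}$ such blocks, each of value $\prod_hF(T^h)^{(q_h+o(1))L}$. Apply the last inequality to their sum and take $L$-th roots.
\end{proof}

Let $a,b\in\{\frac12,\frac32,\dots\}$, and let $c$ be a positive integer. We use two kinds of window, both with $|I|=a+\frac12$:
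\begin{itemize}
\item $P(a,b)$ has $|J|=b+\frac12$ and $K=I+J$, so it has $a+b$ outputs;
\item $Q(a,c)$ has $|K|=c$ and $J=K-I$.
\end{itemize}
The next lemma combines many-block versions of the two splittings of \cite{OAI,Uzn}, and records how the outputs are transformed.

\begin{lemma}\label{lem:split}
Let $W(w)$ stand either for $P(a,w-a)$ throughout or for $Q(a,w)$ throughout. Let $\Delta$ be a positive integer such that $W(w-\Delta)$ is defined, let $N$ be even, and suppose that
\[
g=\left\lfloor\frac{(N-1)\Delta-a}{a+b+c}\right\rfloor\ge1 .
\]
After $O(\log N)$ shears and an invertible change of the $y$-variables, $W(w)\otimes E_x(N)$ degenerates to a sum sharing $x$ of $N-1$ copies of $W(w-\Delta)$, $g$ copies of $P(a,b)$ and $g$ copies of $Q(a,c)$. Before and after each shear, each of its halves can be partitioned into at most $3N^2$ segments with $|I|=a+\frac12$.
\end{lemma}

\begin{proof}
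The system consists of $N$ copies of $W(w)$ with the same $x$. Index copy $r\in\{0,\dots,N-1\}$ by the shifted intervals $J_r=J+r\Delta$ and $K_r=K+r\Delta$. It has variables $y^r_j$ for $j\in J_r$ and outputs $o^r_m=\sum_ix_iy^r_{m-i}$ for $m\in K_r$. Symbols outside these ranges are zero, and $J_N=K_N=\emptyset$. Call the variable $(r,j)$ \emph{final} if $j\notin J_{r+1}$, and the output $(r,m)$ \emph{final} if $m\notin K_{r+1}$. Each position $j$ has one final variable, and each position $m$ has one final output.

\emph{First splitting, for $P$.} Replace variables and outputs by the prefix sums $\hat y^r_j=\sum_{r'\le r}y^{r'}_j$ and $\hat o^r_m=\sum_{r'\le r}o^{r'}_m$. Let $Y_j$ be the new final variable at position $j$. Since $K_r=I+J_r$, a final output equals $\sum_ix_iY_{m-i}$. The non-final outputs of copy $r$ form the full product of $x$ with $(\hat y^r_j)_{j\in J_r\cap J_{r+1}}$, plus terms involving $Y$. Weight $1$ on the final variables and $-1$ on the final outputs removes these extra terms.

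\emph{First splitting, for $Q$.} Use instead the differences $\hat y^r_j=y^r_j-y^{r+1}_j$ and $\hat o^r_m=o^r_m-o^{r+1}_m$, and again call the final variables $Y_j$. Since $J_r=K_r-I$, a non-final output equals $\sum_ix_i\hat y^r_{m-i}$ and involves only non-final variables of its own copy. A final output equals $\sum_ix_iY_{m-i}$ plus terms involving non-final variables. Weight $1$ on the non-final variables and $-1$ on the non-final outputs removes these terms.

In both cases we obtain a sum sharing $x$ of $N-1$ copies of $W(w-\Delta)$ and one copy of $W(w+(N-1)\Delta)$.

\emph{Second splitting.} By deleting variables and outputs, reduce this last block to $Q(a,g(a+b+c))$. Cut its outputs into alternating intervals $K'$ of length $a+b$ and $K''$ of length $c$. Associate with $K'$ the interval $J'$ such that $I+J'=K'$, and with $K''$ the interval $J''=K''-I$. These intervals of variables are consecutive and disjoint. Delete the $y$-variables of this block that lie outside them. A variable of $J'$ occurs only in its own $K'$, and an output of $K''$ involves only its own $J''$. Weight $1$ on every $J''$ and $-1$ on every $K''$ therefore removes all cross terms. This leaves $g$ copies each of $P(a,b)$ and $Q(a,c)$.

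\emph{The shears.} For each position $m$ we must transform a list of at most $N$ outputs. Prefix sums can be computed in place by $O(\log N)$ rounds of disjoint additions~\cite{BK}: add item $2i-1$ to item $2i$, recurse on the even items, and add item $2i$ to item $2i+1$. Differences are obtained by undoing suffix sums.

The positions $m$ fall into at most $2N$ intervals on which $\{r:m\in K_r\}$ is constant. Use the same schedule throughout each interval. At all times, the outputs with a given $r$ in a given interval form a segment. There are at most $2N^2$ of these segments. In a round, put the sources of the additions in $Z_1$ and their targets in $Z_2$. The number of other outputs is even, since $Nw$ is even. Divide them equally between the halves, cutting at most one segment, and match them with coefficient zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fan}]
We first prove (\ref{eq:goal}). Let $T^*$ be $T$ with $x$ and $y$ exchanged. The map $F^*(T)=F(T^*)$ is an $s$-character with $p_x$ and $p_y$ exchanged, so the preceding lemmas apply to it too. Put $\bar p=(p_x+p_y)/2$ and
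\[
\Phi(T)=|T|\left(\frac{\ln F(T)+\ln F^*(T)}2-\bar p\ln|T|\right),\qquad
u(a)=\frac{\Phi(P(a,a))+\Phi(Q(a,2a))}{4a}.
\]
Note that $\Phi(T^*)=\Phi(T)$. We will compare upper and lower bounds on the growth of $u$.

Both $P(a,a)$ and $Q(a,2a)$ have $2a$ outputs and are $\le_1\Cy_M$ for a power of two $M<8a$. So Lemma~\ref{lem:fft} gives
\begin{equation}\label{eq:upper}
\limsup_{a\to\infty}\frac{u(a)}{\ln a}\le1-\bar p+O(\mu).
\end{equation}
For the lower bound, let $N=2\lceil s^{-3}\rceil$, let $a$ be large in terms of $s$, and let $\Delta=\Theta(s^{1/3}a)$ be an integer.

\emph{A step sharing $x$.} Let $2a\le w\le3a$, and apply Lemma~\ref{lem:split} with $b=a$ and $c=2a$. Put $k=\lceil s^5a\rceil$. Lemma~\ref{lem:window}(b) and (\ref{eq:near}) give $F(W(w)\otimes E_x(N))\ge e^{-O(\eta)}Nwf_k$, and we have $3N^2\le sNw/k$. By Lemma~\ref{lem:seq}, the shears increase $\ln F$ by at most $O(\mu\lambda)$.

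Apply Lemma~\ref{lem:sep} to the resulting sum. Spread mass $1-\Delta/w$ evenly over the $N-1$ copies of $W(w-\Delta)$, and mass $\Delta/(2w)$ evenly over each of the two families of $g$ blocks. Since $g=(1+O(s^2))N\Delta/(4a)$, every block has $q_h=(1+O(s^2))|T^h|/(Nw)$. Thus
\[
H(q)=\ln(Nw)-\sum_hq_h\ln|T^h|+O(s^2),\qquad H(q)=O(\lambda).
\]
The terms $p_x\ln N$ on the two sides cancel, and we obtain
\[
\ln F(W(w))-p_x\ln w\ge\sum_hq_h\bigl(\ln F(T^h)-p_x\ln|T^h|\bigr)-O(\mu\lambda).
\]
Multiply by $w$ and average with the same inequality for $F^*$:
\begin{equation}\label{eq:xstep}
\Phi(W(w))\ge\Phi(W(w-\Delta))+\Delta\,u(a)-O(a\mu\lambda).
\end{equation}

\emph{A step sharing $z$.} Now let $a'=a+\Delta$ and $c=a+a'$. Read the legs in the order $(z,x,y)$ and reverse the indices of $x$. Then $Q(a',c)$, $Q(a,c)$ and $Q(a,c)^*$ become $P(c-\frac12,a')$, $P(c-\frac12,a)$ and $Q(c-\frac12,a+\frac12)$, respectively. Apply Lemma~\ref{lem:split} in this orientation. Its changes of basis now act on $x$ and $y$, so they do not change $F$.

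It follows that $Q(a',c)\otimes E_z(N)$ has at least the value of a sum sharing $z$ of $N-1+2g$ blocks, each a copy of $Q(a,c)$ or $Q(a,c)^*$. Here $g=(1+O(s^2))N\Delta/(c+2a)$, so
\[
\ln\frac{N-1+2g}N=\ln\frac{2c+\Delta}{2c-\Delta}+O(s^2)\ge\frac\Delta c-O(s^2).
\]
Use Lemma~\ref{lem:sep} with uniform $q$, average over $F$ and $F^*$, and multiply by $c$:
\begin{equation}\label{eq:zstep}
\Phi(Q(a',c))\ge\Phi(Q(a,c))+p_z\Delta-O(a\mu\lambda).
\end{equation}

\emph{Combining the steps.} Inequality (\ref{eq:xstep}), used twice with $a$ and twice with $a'$, gives the following up to errors $O(a\mu\lambda)$:
\begin{align*}
\Phi(P(a,a'))&\ge\Phi(P(a,a))+\Delta u(a), & \Phi(P(a',a'))&\ge\Phi(P(a',a))+\Delta u(a'),\\
\Phi(Q(a,c))&\ge\Phi(Q(a,2a))+\Delta u(a), & \Phi(Q(a',2a'))&\ge\Phi(Q(a',c))+\Delta u(a').
\end{align*}
Add these four inequalities to (\ref{eq:zstep}), and use $P(a',a)=P(a,a')^*$. We get
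\[
4a'u(a')\ge4a\,u(a)+2\Delta\bigl(u(a)+u(a')\bigr)+p_z\Delta-O(a\mu\lambda).
\]
Since $4a'-2\Delta=4a+2\Delta=2c$, this says that $u(a')-u(a)\ge p_z\Delta/(2c)-O(\mu\lambda)$. Moreover,
\[
\ln\frac{a'}a=\ln\frac{c+\Delta}{c-\Delta}=\bigl(1+O(s^{2/3})\bigr)\frac{2\Delta}c=\Theta(s^{1/3}).
\]
With $p_z\le4\sqrt s$ and $\mu\lambda=s^{3/2}\lambda^3$, we conclude that
\[
u(a')-u(a)\ge\Bigl(\frac{p_z}4-O(s^{7/6}\lambda^3)\Bigr)\ln\frac{a'}a .
\]
Iterate this along the sequence $a\mapsto a+\lceil s^{1/3}a\rceil$ and compare with (\ref{eq:upper}). This gives $p_z/4\le1-\bar p+O(s^{7/6}\lambda^3)$, which is (\ref{eq:goal}).

Finally, $F(\mm{4,2,4})=4^{p_x+p_y+p_z/2}$, and $s^{7/6}\lambda^3=o(s)$ as $s\to0$. For small enough $s$, every $s$-character therefore has $F(\mm{4,2,4})\le2^{4+\nu s/2}$. By Lemma~\ref{lem:dual}, $R_s(\mm{4,2,4}^{\otimes L})\le2^{(4+\nu s)L}$ for some $L\ge 1$. Take $b=2^L$.
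\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:ds}}
We now put the propositions together, starting with the data structure.

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
We may assume $\kappa<1$. Proposition~\ref{prop:fan} with $\nu=\kappa/4$ gives the hypothesis of Proposition~\ref{prop:ds}. The bilinear algorithm used there is a finite object that depends only on $\kappa$, so the resulting algorithm is uniform in $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:ds} with $\kappa=1/8$, taking $\gamma\le1/8$, and let $\varepsilon=\gamma/20$. By Propositions~\ref{prop:thin} and~\ref{prop:red}, a product with at most $\Lambda=n^{3/2+\varepsilon}$ ones can be computed, with witnesses, in time $\tilde O(n^{2-\varepsilon})$.

For general $\ell$, first evaluate $\tilde O(\sqrt n)$ random entries of $AB$ directly, in total time $\tilde O(n^{3/2})$. By Chernoff's bound, this gives with high probability a number $L$ such that $\max(\ell,\Lambda)\le L=O(\ell+\Lambda)$.

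We then use Le Gall's reduction \cite[Proposition 4.1]{LG}. For $L\ge n$ and $1\le r\le n$, it computes a product with at most $L$ ones by $\tilde O(r^2)$ time-limited calls to an algorithm for products with at most $100(n+L/r)/r$ ones, plus $\tilde O(n)$ further steps. For $r=\lceil\sqrt{200L/\Lambda}\,\rceil$ and large $n$, this number of ones is at most $\Lambda$. The total time is
\[
\tilde O\bigl((1+\ell/\Lambda)\,n^{2-\varepsilon}\bigr)=\tilde O\bigl(n^{2-\varepsilon}+\ell\,n^{1/2-2\varepsilon}\bigr).\qedhere
\]
\end{proof}

\end{document}
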